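# One Sample Is Optimal for XOS Combinatorial Auctions, but Not for Every Constraint

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wang showed that one sample from each distribution suffices for the optimal ratio 1/2 in the single-item prophet inequality. We prove that the same holds for combinatorial auctions with XOS buyers arriving in any fixed order. The best previous single-sample ratio was about 1/10.4. Our algorithm is a black-box reduction that calls an offline algorithm twice per buyer in expectation, and it runs in expected polynomial time with demand queries. The method also recovers known-distribution ratios for valuations with complements and for general matching with vertex arrivals.

We then show that no such theorem holds for all constraints. For every ε and K, there is a downward-closed set system on which known distributions give ratio 1/2 − ε, while K samples give at most ε.

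## 1. Introduction

There are $m$ items and $n$ buyers. Buyer $i$ has a valuation $R_i$ over bundles, drawn independently from an unknown distribution $D_i$. The algorithm first receives one independent sample $S_i\sim D_i$ for every buyer. The buyers then arrive in an arbitrary order, fixed before any values are drawn. When buyer $i$ arrives, the algorithm sees $R_i$ and irrevocably gives her a bundle $A_i$ of unallocated items. It has *ratio* $\alpha$ if $\mathbb E\sum_iR_i(A_i)\ge\alpha\,\mathbb E\,\mathrm{OPT}(R)$ on every instance. Throughout, rules are measurable and values have finite means.

A valuation is *MPH-$d$* [15] if it is a maximum of finitely many functions of the form
$$h(T)=\sum_{e\subseteq T,\ 1\le|e|\le d}h_e,\qquad h_e\ge0.$$
MPH-1 is the class *XOS*, which contains all monotone submodular valuations. Larger $d$ allows complements.

### Previous results

For one item, no algorithm beats 1/2 even with known distributions [19]. Azar, Kleinberg and Weinberg [3] initiated the study of prophet inequalities from samples. Wang [25] (see also [24]) attained 1/2 for one item with one sample. Abdi et al. [1] recently extended this to matroids in a fixed order.

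For XOS auctions with known distributions, the optimal ratio is 1/2, by Feldman, Gravin and Lucier [16]. With one sample, Dütting et al. [13] obtained 1/576, and Chawla and Dang [8] improved this to $1/(6\sqrt3)\approx1/10.4$. Rubinstein and Singla [23] obtained $1/2-\varepsilon$ with a truthful mechanism that uses $O(\log\log m)$ samples. For subadditive buyers, the best ratios are 1/120 with one sample [9] and 1/4 with known distributions [20].

To our knowledge, the optimal single-sample ratio in adversarial order was open even for bipartite matching [7, 17].

### New results

A *fractional allocation* gives each buyer a distribution over bundles, such that each item's probabilities sum to at most one over the buyers. Ordinary allocations are a special case. An *offline rule* $\Phi$ is a possibly randomized map from valuation profiles to fractional allocations. We write $\Phi_i(v)$ for a bundle drawn from buyer $i$'s distribution. Put
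$$\alpha_1=\frac12,\qquad \alpha_d=\frac1{2d-1+2\sqrt{d(d-1)}}\quad(d\ge2).$$

**Theorem 1.** *For every $d$ and every offline rule $\Phi$, there is a single-sample algorithm for MPH-$d$ buyers such that, for every buyer $i$,*
$$\mathbb E\,R_i(A_i)\ \ge\ \alpha_d\,\mathbb E\,R_i(\Phi_i(R)).$$
*It makes at most two calls to $\Phi$ per buyer in expectation and need not know the order. In particular, one sample gives the optimal ratio $1/2$ for XOS combinatorial auctions.*

An optimal fractional allocation is a solution of the configuration LP, which can be solved in polynomial time with demand queries [4]. So the ratio $\alpha_d$ is attained in expected polynomial time with demand queries. For submodular buyers and value queries only, the offline algorithm of [6] gives ratio $(1-1/e)/2$.

**Theorem 2.** *One sample gives ratio $1/(1+\rho)$ in every environment with blocking number at most $\rho$ (defined in Section 4). In particular, it gives:*

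- *$1/(d+1)$ for arbitrary valuations over bundles of at most $d$ items;*
- *$1/3$ for matching in general graphs with edge arrivals;*
- *the optimal $1/2$ for matching in general graphs with vertices arriving in a known order.*

The algorithm of Theorem 2 may take exponential time. The table compares both theorems with the best bounds we know of.

| Setting | Known distributions | One sample, before | One sample, here |
|---|---|---|---|
| XOS auctions | 1/2, tight [16] | 1/10.4 [8] | **1/2** |
| Bipartite matching, one-sided arrivals | 1/2, tight [16] | 1/5.83 [17] | **1/2** |
| General matching, vertex arrivals | 1/2, tight [14] | 1/11.66 (via edge arrivals) | **1/2** |
| General matching, edge arrivals | 0.344 [21] | 1/11.66 [17] | **1/3** |
| Bundles of size at most $d$ | $1/(d+1)$ [11] | $1/(d+1)$ in random order [22] | $1/(d+1)$ |
| MPH-$d$ auctions, $d\ge2$ | $\alpha_d$ [5] | | $\alpha_d$ |

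Together with the matroid theorem, these results suggest that one sample might always be as good as the distributions, at least up to a constant factor. This is false. Consider the standard selection problem: elements with independent nonnegative weights arrive online, and the accepted set must lie in a known downward-closed family.

**Theorem 3.** *For every $\varepsilon\in(0,1/2)$ and integer $K\ge1$, there is a finite downward-closed family such that:*

*(a) with known distributions, ratio $1/2-\varepsilon$ is achievable for all distributions and every fixed order;*

*(b) with $K$ samples per element, no algorithm has ratio above $\varepsilon$, even for a known order;*

*(c) in the secretary model (adversarial weights, random order), no algorithm has ratio above $\varepsilon$.*

**Scope.** Theorems 1 and 2 need the order to be independent of the realized samples and values, as in [1, 23]. Some earlier guarantees, including those of [9, 25], also allow orders that depend on the values. We make no claim for that stronger adversary.

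### The idea

Each buyer requests the bundle that $\Phi$ gives her in a hybrid profile. Future buyers are represented by their samples. Each past buyer is represented by a *fresh* random choice between her sample and her real valuation.

This has two effects. First, given the samples of the current and future buyers, the request is independent of what has been sold. Second, under the same conditioning, all earlier hybrid profiles have one common distribution, which the algorithm can sample. It can therefore correct exactly for the chance that an item is already gone.

Several ingredients have precedents. Re-solving an offline problem at each arrival comes from Kesselheim et al. [18]. Hybrids of sample and real values appear in [1, 22], and resampling observed values to gain independence appears in [12]. Chawla and Dang [9] draw synthetic profiles from two extra samples per buyer to bound contention up to a constant. Serving each request with exactly the same probability is the idea behind Alaei's magician [2] and the schemes of Ezra et al. [14]. The new step is the exact conditional identity of Lemma 4, which lets us use that idea without knowing any distribution.

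## 2. Hybrid profiles

For the analysis, number the buyers in arrival order. Generate the input by drawing independent $v_i^0,v_i^1\sim D_i$ and a uniform $\sigma\in\{0,1\}^n$, and setting
$$S_i=v_i^{\sigma_i},\qquad R_i=v_i^{1-\sigma_i}.$$

**In Sections 2–4 we fix all the pairs $(v_i^0,v_i^1)$.** Our bounds hold for every choice of pairs, that is, in the two-sided Game of Googol [10]. Averaging over the pairs gives the theorems. We identify $z\in\{0,1\}^n$ with the profile $(v_1^{z_1},\dots,v_n^{z_n})$.

In round $i$, a *fresh mix* is a tuple $C_{<i}$ in which each $C_k$, for $k<i$, is $S_k$ or $R_k$ according to a new fair coin. Using a fresh mix, the algorithm forms buyer $i$'s *query* and *request*:
$$Q^i=(C_{<i},\,R_i,\,S_{>i}),\qquad T_i=\Phi_i(Q^i).$$
Every call to $\Phi$ uses new randomness. For $1\le i\le n+1$, define the subcube
$$H_i=\{z\in\{0,1\}^n: z_k=\sigma_k\text{ for all }k\ge i\}.$$

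**Lemma 4.** *Conditional on $\sigma_{\ge i}$, the following hold.*

1. *For every $k<i$, the query $Q^k$ is uniform on $H_i$. So is the profile $(C_{<i},S_{\ge i})$ formed from a fresh mix.*
2. *Anything computed in round $i$ from fresh mixes, $R_i$, $S_{\ge i}$ and new coins is independent of rounds $1,\dots,i-1$.*

*Proof.* A mix coin $\xi$ for buyer $k$ selects the valuation with index $\sigma_k\oplus\xi$. Given $\sigma$, all these indices, over all mixes and rounds, are independent fair bits. So they are jointly independent of $\sigma$, and we may regard the indices themselves as the algorithm's coins.

As a point of the cube, $Q^k=(u_{<k},\,1-\sigma_k,\,\sigma_{>k})$, where $u_{<k}$ consists of such coins. Its first $i-1$ coordinates are independent fair bits, independent of $\sigma_{\ge i}$. Its other coordinates equal $\sigma_{\ge i}$. The same is true of $(C_{<i},S_{\ge i})$. This proves (1).

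Given $\sigma_{\ge i}$, the valuations $R_i$ and $S_{\ge i}$ are fixed. A computation as in (2) then depends only on the coins of round $i$. The earlier rounds depend only on $\sigma_{<i}$ and their own coins. This proves (2). ∎

Taking $i=n+1$ shows that every query is uniform on the cube, as is $R$. Since the $i$-th entry of $Q^i$ is $R_i$,
$$\mathbb E\,R_i(T_i)=\mathbb E\,R_i(\Phi_i(R)).\tag{1}$$

## 3. Proof of Theorem 1

Fix $\gamma\in(0,1]$ and put $\beta=1/(1+\gamma)$, so that $\gamma\beta=1-\beta$. For XOS buyers we will take $\gamma=1$ and $\beta=1/2$.

> **Algorithm, round $i$.**
>
> 1. Declare buyer $i$ *active* with probability $\gamma$. An inactive buyer gets nothing.
> 2. Compute the request $T_i$ and set $B=T_i$.
> 3. Draw $G$ with $\Pr[G=g]=\beta(1-\beta)^g$ for $g=0,1,2,\dots$. Apply the following *filter* $G$ times. Draw a fresh mix and run $\Phi$ on $(C_{<i},S_i,S_{>i})$. Keep each $j\in B$ with probability equal to the fraction of $j$ that this run assigns to buyers $1,\dots,i-1$.
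> 4. Allocate $A_i=B\setminus(A_1\cup\dots\cup A_{i-1})$.

If $\Phi$ returns ordinary allocations, a filter keeps exactly those items that go to past buyers. The output is always feasible. The expected number of calls in a round is $\gamma(1+\mathbb EG)=\gamma(1+\gamma)\le2$. For the analysis, we define $T_i$ for inactive buyers too.

**Lemma 5.** *For every buyer $i$ and item $j$,*
$$\Pr[\,j\in A_i\mid\sigma_{\ge i},\,T_i,\ i\text{ active}\,]=\beta\cdot\mathbf 1[j\in T_i].$$

*Proof.* We use induction on $i$. Let $x_{kj}(z)=\Pr[j\in\Phi_k(z)]$. Condition on $\sigma_{\ge i}$, let $Z$ be uniform on $H_i$, and put
$$y=\mathbb E_Z\sum_{k<i}x_{kj}(Z).$$
Then $0\le y\le1$, because $\Phi$ returns fractional allocations.

For $k<i$, the induction hypothesis gives
$$\Pr[j\in A_k\mid\sigma_{\ge k}]=\gamma\beta\,\Pr[j\in T_k\mid\sigma_{\ge k}].$$
Averaging over $\sigma_k,\dots,\sigma_{i-1}$ and applying Lemma 4(1), we get
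$$\Pr[j\in A_k\mid\sigma_{\ge i}]=(1-\beta)\,\mathbb E_Z\,x_{kj}(Z).$$
The bundles $A_k$ are disjoint, so
$$\Pr[\,j\text{ is unallocated before round }i\mid\sigma_{\ge i}\,]=1-(1-\beta)y.\tag{2}$$

Now suppose $i$ is active and $j\in T_i$. By Lemma 4(1), each filter keeps $j$ with probability $y$, independently of $T_i$ and of the other filters. So $j$ survives step 3 with probability
$$\sum_{g\ge0}\beta(1-\beta)^gy^g=\frac{\beta}{1-(1-\beta)y}.\tag{3}$$

By Lemma 4(2), steps 1–3 are conditionally independent of the event in (2). The required probability is therefore the product of (2) and (3), which is $\beta$. If $j\notin T_i$, it is zero. ∎

Condition on $\sigma_{\ge i}$, on $T_i$, and on $i$ being active. This fixes $R_i$. Among the functions whose maximum is $R_i$, choose $h$ with $h(T_i)=R_i(T_i)$. By Lemma 5 and a union bound, each $e\subseteq T_i$ with $|e|\le d$ lies in $A_i$ with probability at least $1-d(1-\beta)$. Since $R_i\ge h$, the conditional expectation of $R_i(A_i)$ is at least $(1-d(1-\beta))R_i(T_i)$.

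Removing the conditioning and using (1),
$$\mathbb E\,R_i(A_i)\ \ge\ \gamma\Big(1-\frac{d\gamma}{1+\gamma}\Big)\,\mathbb E\,R_i(\Phi_i(R)).$$

For $d=1$, the choice $\gamma=1$ gives the factor $1/2$. For $d\ge2$, write $t=1+\gamma$, so that the factor equals $2d-1-(d-1)t-d/t$. The choice $t=\sqrt{d/(d-1)}\in(1,2)$ gives
$$2d-1-2\sqrt{d(d-1)}=\alpha_d.$$

Taking $\Phi$ optimal and summing over buyers gives ratio $\alpha_d$. For XOS this is optimal, since a single item is a special case. ∎

## 4. Proof of Theorem 2

In a general *environment*, buyer $i$ has a finite outcome set $X_i$ containing a null outcome $\varnothing$. Her valuation is any nonnegative function on $X_i$ that vanishes at $\varnothing$. The feasible outcome profiles form a nonempty family that is closed under replacing outcomes by $\varnothing$. We say that $a\in X_i$ *fits* after $b_1,\dots,b_{i-1}$ if $(b_1,\dots,b_{i-1},a,\varnothing,\dots,\varnothing)$ is feasible.

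**Definition.** The *blocking number* is at most $\rho$ if, for every $i$ and $a\in X_i$, there are weights $w(k,b)\ge0$ for $k<i$ and $b\in X_k$, with $w(k,\varnothing)=0$, such that every feasible profile $(b_1,\dots,b_n)$ satisfies:

- $\sum_{k<i}w(k,b_k)\le\rho$;
- $\sum_{k<i}w(k,b_k)\ge1$ if $a$ does not fit after $b_1,\dots,b_{i-1}$.

The three examples in the theorem satisfy this definition.

- *Bundles of at most $d$ items.* Take $w(k,b)=|a\cap b|$, which gives $\rho=d$.
- *Edge arrivals.* This is the case $d=2$, with vertices as items.
- *Vertex arrivals.* The outcomes of vertex $i$ are its edges to earlier vertices. The edge $a=\{u,i\}$ fails to fit only if $u$ is already matched. Take $w(k,b)=\mathbf 1[u\in b]$, which gives $\rho=1$.

Let $\Phi$ be any deterministic rule that returns feasible profiles, and put $c=1/(1+\rho)$. We define the algorithm round by round. Once rounds $1,\dots,i-1$ are defined on all inputs, let
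$$p_i(a)=\Pr[\,a\text{ fits after }A_1,\dots,A_{i-1}\mid\sigma_{\ge i}\,].$$

The algorithm can compute $p_i(a)$. The earlier rounds use only $(S_k,R_k)_{k<i}$ and $S_{\ge i}$. So it suffices to average over the $2^{i-1}$ ways of swapping within the observed pairs, and over the algorithm's own random choices.

> **Algorithm, round $i$.** Compute the request $T_i$. If it fits, *grant* it with probability $c/p_i(T_i)$. Set $A_i=T_i$ if it is granted, and $A_i=\varnothing$ otherwise.

We prove by induction that $p_i(a)\ge c$ for all $a$, so that the round is well defined, and that
$$\Pr[\,T_i\text{ is granted}\mid\sigma_{\ge i},\,Q^i\,]=c.\tag{4}$$

Let $Z$ be uniform on $H_i$. For $k<i$ and $b\ne\varnothing$, equation (4) for buyer $k$ and Lemma 4(1) give
$$\Pr[A_k=b\mid\sigma_{\ge i}]=c\,\Pr_Z[\Phi_k(Z)=b].$$
Using the weights for $(i,a)$,
$$1-p_i(a)\le\mathbb E\Big[\sum_{k<i}w(k,A_k)\,\Big|\,\sigma_{\ge i}\Big]=c\,\mathbb E_Z\sum_{k<i}w(k,\Phi_k(Z))\le c\rho=1-c.$$
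So $p_i(a)\ge c$. By Lemma 4(2), conditioning also on $Q^i$ does not change the law of the earlier outcomes. Hence $T_i$ fits with conditional probability $p_i(T_i)$, which proves (4).

By (4) and (1), $\mathbb E\,R_i(A_i)=c\,\mathbb E\,R_i(\Phi_i(R))$. Taking $\Phi$ optimal proves the theorem. ∎

**Corollary 6.** *Suppose $\Phi$ is the allocation rule of a deterministic, dominant-strategy truthful, individually rational mechanism with nonnegative payments, such as VCG. When a request is granted, charge the buyer her payment at her query profile. If buyers report without seeing the samples or the history, truthful reporting is a Bayes–Nash equilibrium for every product prior. Expected welfare and revenue are exactly $c$ times those of the offline mechanism.*

*Proof.* Suppose the earlier buyers are truthful. Neither the function $p_i$ nor the earlier rounds depend on buyer $i$'s report, so (4) holds whatever she reports. After averaging over the pairs, the other entries of her query have law $\prod_{k\ne i}D_k$. So for every report, her expected value and payment are $c$ times those in the offline mechanism. ∎

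## 5. Proof of Theorem 3

The ground set has many levels. Accepting many elements from one level forces the algorithm to commit to short lists that predict coincidences in all later levels. Under a known product distribution, any likely coincidence can be predicted. With only a few samples, coincidences can be certain and still unpredictable.

### 5.1 The set system

Set
$$L=\lceil10/\varepsilon\rceil,\quad \delta=\frac1{KL^2},\quad N=KL^3,\quad \eta=\frac{\delta^2}{8},$$
$$s=\lceil L/\eta\rceil,\quad D=L\ln(1/\delta),\quad q=\lceil DsL^5/\eta\rceil.$$
We do not optimize the size of the system, which is very large.

We define disjoint sets of *positions* $V_L,V_{L-1},\dots,V_1$ in that order, and write $n_\ell=|V_\ell|$.

- A *list system* $\Lambda_\ell$ assigns to each unordered pair of positions in $V_\ell$ a subset of $[q]$ of size at most $s$.
- A *key* for level $\ell$ is a tuple $\kappa=(\Lambda_{\ell+1},\dots,\Lambda_L)$. Let $\mathcal K_\ell$ be the set of keys. Level $L$ has a single, empty key.
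- Put $V_\ell=[L]^{\mathcal K_\ell}\times[N]$. The $\kappa$-coordinate of $u\in V_\ell$ is its *color* $\chi_\kappa(u)\in[L]$.

Call a key $\kappa$ *compatible* with $P\subseteq V_\ell$ if $\chi_\kappa$ misses some color on $P$. If $g$ keys are compatible with $P$, then $|P|\le(1-1/L)^gn_\ell\le e^{-g/L}n_\ell$. Therefore
$$|P|\ge\delta n_\ell\quad\Longrightarrow\quad\text{at most }D\text{ keys are compatible with }P.\tag{5}$$

An *element* of level $\ell$ is a pair $(u,t)$ with $u\in V_\ell$ and $t\in[q]^{V_\ell\setminus\{u\}}$. It sits at position $u$ and carries one *tag* for each other position of its level. Two elements $(u,t)$ and $(u',t')$ at distinct positions of level $\ell$ form a *surprise* for $\Lambda_\ell$ if
$$t_{u'}=t'_u\notin\Lambda_\ell(\{u,u'\}).$$

A set $X$ of elements is *feasible* if there are list systems $\Lambda_1,\dots,\Lambda_L$ and colors $c_1,\dots,c_L$ such that, in every level $\ell$:

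- **(F1)** $X$ has at most one element at each position;
- **(F2)** $X$ uses no position $u$ with $\chi_{(\Lambda_{\ell+1},\dots,\Lambda_L)}(u)=c_\ell$;
- **(F3)** $X$ contains at most $\eta n_\ell^2$ surprises for $\Lambda_\ell$.

A witness for $X$ is also a witness for its subsets, so the family is downward closed.

### 5.2 Known distributions: proof of (a)

At each position $u$, simulate the classical single-choice prophet rule [19] on the elements at $u$. It picks at most one *candidate* $Y_u$. The candidates are independent across positions. By (F1), their total expected weight is at least $\frac12\mathbb E\,\mathrm{OPT}$.

Let $\pi_{u,u'}(a)$ be the probability that $Y_u$ exists and has tag $a$ for $u'$. Before any arrival, choose
$$\Lambda_\ell(\{u,u'\})=\{a:\ \pi_{u,u'}(a)\ge2/s\ \text{ or }\ \pi_{u',u}(a)\ge2/s\}.$$
Each list has at most $s$ tags. Choose the colors $c_\ell$ uniformly at random. Accept each candidate if doing so preserves (F2) and (F3) for these choices.

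Fix $u_0\in V_\ell$ and condition on $Y_{u_0}$ and its weight. Every pair of positions has an endpoint other than $u_0$. Given the candidate at the opposite endpoint, a surprise requires this endpoint to produce one specific unlisted tag. This has probability at most $2/s$.

So the expected number of surprises among all candidates of level $\ell$ is at most $n_\ell^2/s$. By Markov's inequality, it exceeds $\eta n_\ell^2$ with probability at most $1/(s\eta)\le1/L$. Also, (F2) excludes $u_0$ with probability $1/L$.

Thus each candidate is accepted with conditional probability at least $1-2/L$. The ratio is at least $1/2-1/L\ge1/2-\varepsilon$. ∎

### 5.3 The hard instances

For each pair $\{u,u'\}$ of positions in the same level, draw a secret tag $\tau_{uu'}\in[q]$ independently and uniformly. The *true element* at $u$ is $e_u=(u,(\tau_{uu'})_{u'})$. All other elements always have weight zero.

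- **Sample model.** Put $p=1/(KL)$. Each true element of level $\ell$ independently has weight $1/(pn_\ell)$ with probability $p$, and zero otherwise. For fixed $\tau$ this is a product distribution. We generate the sample and real weights from coins attached to positions, independently of $\tau$. The levels arrive in the order $1,\dots,L$, each in a fixed internal order.
- **Secretary model.** Each true element of level $\ell$ has weight $1/n_\ell$. All elements receive independent uniform arrival times in $[0,1]$, independently of $\tau$.

Take the singleton lists $\{\tau_{uu'}\}$ and any colors. The true elements allowed by (F2) then form a feasible set, which covers a $1-1/L$ fraction of the positions in each level. So in both models, for every $\tau$,
$$\mathbb E\,\mathrm{OPT}\ge L-1\ge5/\varepsilon.$$
It therefore suffices to show that every algorithm earns at most 5 on average over $\tau$.

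A *checkpoint* is the end of a fixed level in the sample model, or a fixed time in the secretary model. A position is *hidden* at a checkpoint if the algorithm has not yet seen a positive weight there, either in a sample or on arrival.

**Lemma 7.** *Fix levels $\ell<\ell'$ and a checkpoint. With probability at least $1-L^{-5}$, one of the following fails:*

1. *by the checkpoint, the algorithm has accepted at least $\delta n_\ell$ elements of level $\ell$;*
2. *it eventually accepts at least $\delta n_{\ell'}$ true elements of level $\ell'$ at positions hidden at the checkpoint.*

*Proof.* If (1) holds, then by (5) at most $D$ keys are compatible with the level-$\ell$ positions accepted by the checkpoint. For each pair in $V_{\ell'}$, let $\Lambda^*(\{u,u'\})$ be the union of its lists in those keys. If (1) fails, let it be empty. These sets have size at most $Ds$. They are determined by the algorithm's coins and its observations up to the checkpoint.

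Call a pair in $V_{\ell'}$ *guessed* if both positions are hidden and $\tau_{uu'}\in\Lambda^*(\{u,u'\})$. Fix all randomness except $\tau_{uu'}$, which affects only $e_u$ and $e_{u'}$. All values of this tag that leave both positions hidden produce the same observations, and hence the same $\Lambda^*$. So each pair is guessed with probability at most $Ds/q$.

Suppose (1) and (2) both hold. By (F2), any witness for the final accepted set uses one of the compatible keys. Its level-$\ell'$ lists are therefore contained in $\Lambda^*$.

Since $\delta n_{\ell'}\ge\delta N=L\ge2$, the elements in (2) form at least $\delta^2n_{\ell'}^2/4=2\eta n_{\ell'}^2$ pairs. Each such pair has matching tags, so it is either guessed or a surprise. By (F3), at least $\eta n_{\ell'}^2$ pairs are guessed. By Markov's inequality, this has probability at most $Ds/(q\eta)\le L^{-5}$. ∎

### 5.4 Samples: proof of (b)

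Call a position *revealed* if it has positive weight in some sample. Call level $\ell$ *dense* if the algorithm accepts at least $\delta n_\ell$ true elements at its unrevealed positions. We split the reward into three parts.

- *Revealed positions.* A position is revealed with probability at most $Kp=1/L$, independently of its real weight. These positions contribute at most 1 in expectation.
- *Unrevealed positions in levels that are not dense.* Each level contributes at most $\delta/p=1/L$, for a total of at most 1.
- *Dense levels.* Apply Lemma 7 to each pair $\ell<\ell'$, with the checkpoint at the end of level $\ell$. Two dense levels exist with probability at most $L^{-3}$, so the expected number of dense levels is at most 2. The total real weight $W_\ell$ of level $\ell$ has mean 1 and variance at most $1/(pN)=L^{-2}$. So dense levels contribute at most $2+\sum_\ell\mathbb E|W_\ell-1|\le3$ in expectation.

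The total is at most 5. ∎

### 5.5 Random order: proof of (c)

Split $[0,1]$ into $L$ equal windows. *Cell* $(\ell,a)$ consists of the true elements of level $\ell$ that arrive in window $a$. Call it *dense* if at least $\delta n_\ell$ of them are accepted. Cells that are not dense contribute at most $L^2\delta\le1$ in total.

Suppose $\ell<\ell'$ and $a<a'$. The positions of cell $(\ell',a')$ are hidden at the end of window $a$. So by Lemma 7, cells $(\ell,a)$ and $(\ell',a')$ are both dense with probability at most $L^{-5}$.

By a union bound, with probability at least $1-1/L$, each of the $2L-1$ diagonals $\ell-a=\text{const}$ has at most one dense cell. The expected number of dense cells is thus at most $2L+L^2/L=3L$.

The weight of each cell has mean $1/L$ and variance at most $1/(LN)\le L^{-4}$. So dense cells contribute at most $3L\cdot L^{-1}+L^2\cdot L^{-2}=4$ in expectation. The total is at most 5, which completes the proof of Theorem 3. ∎

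## 6. Open questions

1. Can one sample give 1/2 for XOS buyers when the order depends on the values?
2. Can one sample give a constant ratio for XOS buyers with a dominant-strategy truthful mechanism? The best known ratio is $\Omega(1/\log\log m)$ [23].
3. Can one sample match the known-distribution ratio for subadditive buyers? Lemma 5 controls only the marginal probability of each item, which is not enough for that class.
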